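\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\mathbb{R}}
\newcommand{\LS}{\mathcal{LS}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\paragraph{\textmd{\textit{#1}}}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmbibl}{Theorem}
\renewcommand{\thethmbibl}{\Alph{thmbibl}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\title{Optimal life span and optimal growth for Kirchhoff equations around global solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
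\maketitle

\begin{abstract}
Solutions to Kirchhoff equations whose data lie within distance $\ep$ of finite dimensional, analytic, or classical quasi-analytic data are known to live for times of order at least $|\log\ep|$, $\log|\log\ep|$, and $\log\log|\log\ep|$, respectively. We prove that all three bounds are optimal.

They are instances of one law. For every nonlinearity, the life span is bounded from below by a logarithmic integral of the Fourier tail of the data. For a suitable positive rational nonlinearity this bound is attained, up to constants, on every bounded domain.

The construction also gives global analytic solutions whose Sobolev norms grow exponentially in time, and quasi-analytic ones with double exponential growth. Hence the known growth estimates are optimal too.

\medskip
\noindent{\bf Mathematics Subject Classification 2020 (MSC2020):} 35L90, 35L72, 35B44, 37J46.
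\end{abstract}

\section{Introduction}

Let $A$ be a nonnegative self-adjoint operator on a real Hilbert space $H$, and let $m:[0,+\infty)\to\re$ be a $C^1$ function bounded from below by a positive constant. We study the Cauchy problem
\begin{equation}\label{K}
u''(t)+m\left(|A^{1/2}u(t)|^2\right)Au(t)=0,\qquad u(0)=u_0,\quad u'(0)=u_1 .
\end{equation}
When $A$ is the Dirichlet Laplacian, this is Kirchhoff's model for a vibrating string or membrane.

\head{Global existence and blow-up}

The problem is locally well posed in $D(A^{3/4})\times D(A^{1/4})$, see \cite{AP}. Solutions are global for analytic data, by the work of Bernstein \cite{Be}, and for quasi-analytic data, by the work of Nishihara \cite{Ni} and its extension in \cite{GGqa}. The nonlinearities $m(\sigma)=(a+b\sigma)^{-2}$ have additional conservation laws, which give global solutions in Sobolev spaces (see \cite{Po}, and \cite{BHMP,CKV} for recent developments).

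In the opposite direction, Ghisi and Gobbino showed in \cite{GGroad} that a heteroclinic connection between two simple modes leads to blow-up for the equation with a smooth external force. In \cite{GGbill} they found a nonlinearity with such a connection. Removing the force is posed as an open problem in \cite{GGroad}.

\head{Almost global existence}

Small solutions live for times that grow at least like a power of the inverse of their size, see \cite{BH1,BH2,LX}. Around a large global solution much less is known. Ghisi and Gobbino \cite{GG} proved that a perturbation of size $\ep$ leaves a life span of order at least
\begin{equation}\label{three}
|\log\ep|,\qquad \log|\log\ep|,\qquad \log\log|\log\ep|
\end{equation}
when the unperturbed data are finite dimensional, analytic, or classical quasi-analytic. In the last two cases their proof rests on exponential and double exponential upper bounds for the Sobolev norms of the unperturbed solution.

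They regard (\ref{three}) as weak, and ask whether finer methods give more. One could indeed hope for much more. We know of no published example in which a Sobolev norm of a solution to (\ref{K}) is unbounded; the chaotic solutions of \cite{BGGH} exhibit only small oscillations of these norms.

\head{Our contribution}

We show that none of these estimates can be improved.
\begin{itemize}
\item For every $m$ and $A$, Theorem~\ref{thm:lower} bounds the life span from below by a logarithmic integral of the tail of the data. For data whose Fourier coefficients decay like $e^{-\varphi(\lambda)/2}$, perturbations of size $\ep$ therefore live for a time of order at least
\begin{equation}\label{law}
\int_1^{+\infty}\frac{\min\{\varphi(\sigma),|\log\ep|\}}{\sigma^2}\,d\sigma .
\end{equation}
This expression contains the three bounds (\ref{three}).

\item Our main result, Theorem~\ref{thm:main}, provides a rational nonlinearity for which (\ref{law}) is the exact order of the life span, on every bounded domain. For each quasi-analytic weight with $\varphi(\sigma)/\sigma$ nonincreasing there is \emph{one} global solution around which the bound is attained for \emph{all} small $\ep$. The perturbations can be measured in any Sobolev norm.

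\item The same solution carries its energy to high frequencies at the largest possible speed. In particular, Bernstein's analytic solutions can have exponentially growing Sobolev norms.
\end{itemize}
An upper bound for a life span is a blow-up statement, so the proof also produces blow-up without external force. In Theorem~\ref{thm:integral} the blow-up time is located, up to constants, for every weight that is not quasi-analytic.

Some choice of $m$ is unavoidable in these results, because of \cite{Po}. Our nonlinearity is decreasing, and we use this in an essential way. We do not decide whether the same conclusions hold for $m(\sigma)=1+\sigma$.

\head{Overview of the technique}

As in \cite{GGroad}, the energy travels along rescaled copies of one heteroclinic connection. Here there is no force. The solution performs $L_n$ oscillations near a simple mode of frequency about $q^n$, and meanwhile the next mode grows by a factor exponential in $L_n$. We prescribe the sequence $L_n$ in advance, and we need two facts beyond the existence of such a solution.
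\begin{itemize}
\item The modes left behind stay small for an \emph{infinite} time. This follows from an adiabatic invariant, combined with a proof that any cascade among these modes is much slower than the main one.
\item Changing the sequence after the index $n$ changes the initial data by an amount exponentially small in $L_n$. Thus a tiny perturbation turns a slow global cascade into a fast one, which ends in finite time.
\end{itemize}

The first transverse connection between simple modes is the one in \cite{GGbill}, obtained from a discontinuous model by a contraction on sequences and then smoothed. We follow the same plan with a different model, because we need a large frequency ratio and information on all the other modes. The underlying method is the anti-integrable limit of \cite{AA}, in the form used for collision chains in \cite{BM}. The cross forms of section~\ref{sec:quant} go back to Shilnikov \cite{Sh}. The proof of the lower bound rearranges the energy estimates of \cite{Ni,GGqa}; for Gevrey data see also \cite{MN}.

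\head{Structure of the paper}

Section~\ref{sec:statements} contains the setting and the results. The nonlinearity is constructed in section~\ref{sec:hetero}. Section~\ref{sec:quant}, the main technical part, builds cascades with a prescribed schedule. The theorems are deduced in section~\ref{sec:proofs}.

\section{Statements}\label{sec:statements}

The first two assumptions below are in force throughout. The third is needed only for the upper bounds.
\begin{description}
\item[\textmd{(Hp-$A$)}] $H$ has an orthonormal basis $\{e_j\}$ with $Ae_j=\lambda_j^2e_j$ and $\lambda_j\geq0$.
\item[\textmd{(Hp-$m$)}] $m$ is of class $C^1$ on $[0,+\infty)$, and $m\geq\nu_0>0$.
\item[\textmd{(Hp-$S$)}] For every $\eta>0$, the interval $[\lambda,(1+\eta)\lambda]$ contains some $\lambda_j$ whenever $\lambda$ is large enough.
\end{description}
By Weyl's law, (Hp-$S$) holds for the Dirichlet Laplacian on every bounded domain, including an interval.

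For $U=(u_0,u_1)\in D(A^{3/4})\times D(A^{1/4})$ we set
\begin{gather*}
a_j(U):=\langle u_1,e_j\rangle^2+\lambda_j^2\langle u_0,e_j\rangle^2,\\
\|U\|_\alpha^2:=\sum_j(1+\lambda_j)^{4\alpha}a_j(U),\qquad
R_U(\lambda):=\sum_{\lambda_j>\lambda}\lambda_ja_j(U).
\end{gather*}
We call $U$ \emph{smooth} if $\|U\|_\alpha$ is finite for every $\alpha$. The \emph{energy} of $U$ is $|u_1|^2+M(|A^{1/2}u_0|^2)$, where $M(\sigma):=\int_0^\sigma m$. We write $U(t):=(u(t),u'(t))$ for the solution with datum $U$.

We use two known results. The first is \cite[Theorem~2.1]{AP}, and the second is part of \cite[Theorem~2.2]{GG}.

\begin{thmbibl}[Local theory]\label{thm:A}
Every $U\in D(A^{3/4})\times D(A^{1/4})$ generates a unique maximal solution $U(t)$, continuous in the same space on an interval $[0,\LS(U))$. The energy is conserved. If the life span $\LS(U)$ is finite, then $\|U(t)\|_{1/4}$ is unbounded.
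\end{thmbibl}

\begin{thmbibl}[Continuous dependence]\label{thm:B}
Let $U_n\to U$ in $D(A^{3/4})\times D(A^{1/4})$, and let $T<\LS(U)$. Then $\LS(U_n)>T$ for large $n$, and $\|U_n(t)-U(t)\|_{1/4}\to0$ uniformly in $[0,T]$.
\end{thmbibl}

\begin{defn}[Weights and worst life span]
A \emph{weight} is a continuous nondecreasing function $\varphi:[0,+\infty)\to[0,+\infty)$. We write $U\in\G_\varphi$ if $\sum_j(1+\lambda_j)e^{\varphi(\lambda_j)}a_j(U)$ is finite, and we set
\[
\Phi(\lambda):=\int_1^\lambda\frac{\varphi(\sigma)}{\sigma^2}\,d\sigma,\qquad
\Psi(s):=\int_1^{+\infty}\frac{\min\{\varphi(\sigma),s\}}{\sigma^2}\,d\sigma .
\]
The weight is \emph{quasi-analytic} if $\Phi(+\infty)=+\infty$. For $\alpha\geq1/4$ and $\ep>0$ we set
\[
\LS_\alpha(U,\ep):=\inf\{\LS(V):\|V-U\|_\alpha\leq\ep\}.
\]
\end{defn}

The lower bound holds for all operators and nonlinearities.

\begin{thm}[Life span and logarithmic integral]\label{thm:lower}
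For every $h>0$ there is $c>0$, depending only on $m$ and $h$, such that every datum with energy at most $h$ satisfies
\begin{equation}\label{th:lower}
\LS(U)\geq c\int_1^{+\infty}\log^+\frac1{R_U(\lambda)}\;\frac{d\lambda}{\lambda^2}.
\end{equation}
\end{thm}

\begin{cor}[Almost global existence]\label{cor:lower}
The following statements hold for $\alpha\geq1/4$ and $\ep\in(0,1)$, with positive constants $c$ and $C$ independent of $\ep$, $t$, $\lambda$.
\begin{enumerate}
\item If $U$ has finitely many Fourier components, then $\LS_\alpha(U,\ep)\geq c|\log\ep|$.
\item If $\varphi$ is quasi-analytic and $U\in\G_\varphi$, then the solution is global and
\[
\LS_\alpha(U,\ep)\geq c\,\Psi(|\log\ep|)-C .
\]
Moreover, $R_{U(t)}(\lambda)\leq Ce^{-\varphi(\lambda)/2}$ whenever $\lambda\geq1$ and $0\leq t<c\,\Phi(\lambda)-C$.
\end{enumerate}
\end{cor}

The main result says that each of these estimates is attained. We write $f(\ep)\asymp g(\ep)$ if $f/g$ lies between two positive constants for all small $\ep>0$.

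\begin{thm}[Optimal life span and optimal growth]\label{thm:main}
There exist $\delta\in(0,1)$ and a positive integer $N$ such that, for the nonlinearity
\begin{equation}\label{def:m}
m(\sigma):=\frac{1+\delta^2\sigma^N}{1+\sigma^N}
\end{equation}
and for every operator satisfying (Hp-$A$) and (Hp-$S$), the following statements hold.
\begin{enumerate}
\item \emph{(Finite dimensional data).} There is a datum $\overline U$ with one Fourier component such that
\[
\LS_\alpha(\overline U,\ep)\asymp|\log\ep|\qquad\forall\alpha\geq1/4 .
\]
\item \emph{(Analytic and quasi-analytic data).} Let $\varphi$ be a quasi-analytic weight with $\varphi(\sigma)/\sigma$ nonincreasing. There is a smooth datum $U\in\G_\varphi$ such that
\[
\LS_\alpha(U,\ep)\asymp\Psi(|\log\ep|)\qquad\forall\alpha\geq1/4 .
\]
\item \emph{(Growth).} For the global solution with the datum of statement~(2) there is $C>0$ such that
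\begin{equation}\label{th:growth}
\sum_{\lambda_j>\lambda}a_j(U(t))\geq\frac1C\qquad\forall\lambda\geq1,\quad\forall t\geq C(1+\Phi(\lambda)).
\end{equation}
\end{enumerate}
\end{thm}

\begin{rmk}[The two classical weights]
For $\varphi(\sigma)=r_0\sigma$, both $\Phi$ and $\Psi$ grow like a logarithm. For $\varphi(\sigma)=\sigma/\log(2+\sigma)$, both grow like a double logarithm. Hence Theorem~\ref{thm:main} gives the following, for some $\beta>0$, every $\alpha>0$, and all large $t$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\text{data}&\text{worst life span}&\|U(t)\|_\alpha^2&\sum_je^{\varphi(\lambda_j)}a_j(U(t))\\ \hline
\text{analytic}&\asymp\log|\log\ep|&\geq\exp(\alpha\beta t)&\geq\exp\exp(\beta t)\\
\text{quasi-analytic}&\asymp\log\log|\log\ep|&\geq\exp(\alpha\exp(\beta t))&\geq\exp\exp\exp(\beta t)
\end{array}
\]
Together with statement~(1), this matches all the estimates of \cite[Theorems~2.5 and~2.6]{GG}, up to the values of the constants.
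\end{rmk}

Finally, (\ref{th:lower}) is sharp also when the integral is finite. No regularity of the weight is required here.

\begin{thm}[Optimality of the logarithmic integral]\label{thm:integral}
Let $m$ and $A$ be as in Theorem~\ref{thm:main}. There are positive constants $h$, $\lambda_*$, $C$ with the following property. For every weight $\varphi$ that is not quasi-analytic there is a smooth datum $U\in\G_\varphi$ with energy $h$ such that
\[
R_U(\lambda)\leq Ce^{-\varphi(\lambda)}\quad\forall\lambda\geq\lambda_*,\qquad
\LS(U)\leq C\left(1+\int_{\lambda_*}^{+\infty}\frac{\varphi(\sigma)}{\sigma^2}\,d\sigma\right).
\]
\end{thm}

\section{A heteroclinic connection}\label{sec:hetero}

After rescaling, solutions to (\ref{K}) with finitely many components solve a system of the form
\begin{equation}\label{sys}
v_k'=\omega_kp_k,\qquad p_k'=-\omega_k\,m(\sigma)\,v_k,\qquad \sigma:=\sum_kv_k^2 .
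\end{equation}
We call $z_k:=(v_k,p_k)$ the $k$-th \emph{mode} and $\omega_k>0$ its frequency. We work on the energy level $\sum_kp_k^2+M(\sigma)=h$.

A \emph{simple mode} is a solution with only one nonzero $z_k$. Let $(\bar v,\bar p)$ be the simple mode with frequency $1$ and initial value $(0,\sqrt h)$. Let $\tau$ be its period, and let $\bar c:=m(\bar v^2)$. We denote by $\M(\rho)$ the matrix that solves $v'=\rho p$, $p'=-\rho\bar cv$ from time $0$ to time $\tau$.

The section $\Sigma_n:=\{v_n=0,\ p_n>0\}$ of the energy level is parametrized by the modes with $k\neq n$. Its origin is a fixed point of the return map, and corresponds to the $n$-th simple mode. The derivative of the return map at the origin is block diagonal, with blocks $\M(\omega_k/\omega_n)$.

\begin{prop}[Choice of the nonlinearity]\label{prop:m}
Let $q:=100+3/4$. There exist $\delta\in(0,1)$, $h>0$, and integers $J\geq2$, $N\geq1$ such that the following statements hold for the nonlinearity (\ref{def:m}), with $\kappa:=|\log\delta|$.
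\begin{enumerate}
\item We have $|\tr\M(\rho)|>2$ for $\rho\in\{q^{-J},\dots,q^{-1},q\}$, and $|\tr\M(\rho)|<2$ for $0<\rho\leq2q^{-J-1}$. The spectral radius of $\M(q)$ is larger than $e^\kappa$.
\item The total variation of $\log\bar c$ in $[0,\tau]$ is at most $8\kappa$.
\item System (\ref{sys}), with $\omega_k=q^k$ for $1-J\leq k\leq1$, has an orbit from the simple mode $0$ to the simple mode $1$, along which the two invariant manifolds meet transversally in the energy level. Only $z_0$ and $z_1$ are nonzero on this orbit.
\end{enumerate}
\end{prop}

\begin{proof}
Statement~(2) is immediate, because $m$ decreases from $1$ to $\delta^2$ and $|\bar v|$ is monotone in each quarter of the period.

For the rest we first replace $m$ by its limit as $N\to+\infty$, namely the step function equal to $1$ for $\sigma<1$ and to $\delta^2$ for $\sigma>1$. We set
\[
d:=\frac1{10q},\qquad h:=1+d^2,\qquad \delta:=q^{-2J-1},
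\]
with $J$ large. On the interface $\sigma=1$ we have $\sum_kp_k^2=d^2$. We call \emph{passage} an arc in $\{\sigma\leq1\}$ with endpoints on the interface, and \emph{flight} such an arc in $\{\sigma\geq1\}$.

Consider a mode $(v,p)$ with frequency $\omega$. In a passage of duration $a$, the vector $(v,p)$ rotates by the angle $\chi=\omega a$. In a flight of duration $b/\delta$, the vector $(\delta v,p)$ rotates by $\psi=\omega b$. If the sines of these angles are nonzero, and the superscripts $-$ and $+$ denote initial and final values, the two rotations are equivalent to
\begin{align}
v^-\sin\chi&=p^-\cos\chi-p^+,& v^+\sin\chi&=p^--p^+\cos\chi,\label{passage}\\
p^-\sin\psi&=\delta(v^+-v^-\cos\psi),& p^+\sin\psi&=\delta(v^+\cos\psi-v^-).\label{flight}
\end{align}

\head{The simple mode}

Half a period consists of a passage with $a=\pi-2\arctan d$ and a flight with $b=\pi-2\arctan(\delta/d)$. Hence $\M(\rho)$ is conjugate to the square of a matrix with determinant $1$ and trace
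\[
2\cos(\rho a)\cos(\rho b)-(\delta+\delta^{-1})\sin(\rho a)\sin(\rho b).
\]
For $q^{-J}\leq\rho\leq q^{-1}$ both sines are at least $2\rho$, so the trace has modulus at least $4q-2$.

For $\rho=q$ and large $J$, both angles lie in $[3\pi/4-1/5,3\pi/4]$ modulo $\pi$. The trace then has modulus at least $1/(2\delta)-2$, and the spectral radius of $\M(q)$ exceeds $1/\delta$. We also record that
\begin{equation}\label{lyap}
\tau\int_0^\tau\bar c(t)\,dt=4(a+b/\delta)(a+b\delta)<40/\delta .
\end{equation}

\head{Three passages}

Now consider only the modes $z_0$ and $z_1$, with frequencies $1$ and $q$. The passages of the two simple modes are called \emph{horizontal} and \emph{vertical}, respectively. We construct a third passage, which enters with $p_1=0$ and leaves with $p_0=0$.

For $\beta\in(0,\pi/3]$, solve the inner linear system with $z_0(0)=(\cos\beta,-d)$ and $z_1(0)=(\sin\beta,0)$. With $\vartheta:=\arctan(d/\cos\beta)$ we have
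\[
p_0(t)=-d\,\frac{\sin(t+\vartheta)}{\sin\vartheta},\qquad p_1(t)=-\sin\beta\,\sin(qt),\qquad \sigma-1=d^2-p_0^2-p_1^2 .
\]
Note that $2q\vartheta\leq2/5<\pi/4$, and that $p_1(\pi-s)^2=\sin^2\beta\,\sin^2(\pi/4+qs)$.

The function $g(\beta):=\sin\beta\,\sin(\pi/4+q\vartheta(\beta))$ has positive derivative, tends to $0$ as $\beta\to0$, and satisfies $g(\pi/3)>d$. Choose $\beta$ with $g(\beta)=d$. At the time $t_*:=\pi-\vartheta$ we then have $p_0=0$ and $\sigma=1$.

Moreover, $p_0^2>d^2$ in $(0,\pi-2\vartheta)$. In $[\pi-2\vartheta,t_*]$ the function $p_1^2$ has negative derivative, and it ends at $d^2$. Thus $\sigma<1$ in $(0,t_*)$, with $\sigma'(0)<0<\sigma'(t_*)$. We call this passage \emph{deflecting}.

To a passage close to one of these three we associate a pair $\zeta\in\re^2$ of \emph{transverse velocities}. It is $(p_1^-,p_1^+)$ in the horizontal case, $(p_0^-,p_0^+)$ in the vertical case, and $(p_1^-,p_0^+)$ in the deflecting case. It vanishes on the three model passages.

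We claim that $\zeta$ is a local coordinate system on the surface of entry states. In the first two cases this follows from (\ref{passage}), since $\sin(qa)$ and $\sin(a/q)$ are nonzero. In the third case, keep $p_1^-=0$ and vary $\beta$. The quantity $\sigma(t_*(\beta))-1=d^2-g(\beta)^2$ has nonzero derivative, hence so does the difference between the exit time and $t_*(\beta)$. Since $p_0'(t_*)\neq0$, the exit value $p_0^+$ has nonzero derivative as well. This proves the claim.

\head{Joining the passages}

Take a sequence of passages indexed by $j\in\mathbb Z$, with coordinates $\zeta_j$, close to horizontal for $j<0$, to deflecting for $j=0$, and to vertical for $j>0$. We want to join the exit of passage $j$ to the entry of passage $j+1$ by a flight.

In this flight we call \emph{principal} the mode $z_0$ if $j<0$, and the mode $z_1$ if $j\geq0$. The other mode is \emph{transverse}. We orient the horizontal and vertical passages so that the principal velocity has opposite signs at the two ends of each flight. If $(v,p)$ is the principal mode and $\omega$ its frequency, we define the duration $b/\delta$ by
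\[
\omega b=\pi-\arctan\left(\delta\,|v^-/p^-|\right)-\arctan\left(\delta\,|v^+/p^+|\right).
\]
The angle $\psi$ of the transverse mode is then $q\pi+O(\delta)$ or $\pi/q+O(\delta)$. Its sine stays away from zero.

Suppose that the transverse mode satisfies (\ref{flight}). Then its value of $\delta^2v^2+p^2$ is the same at the two ends. The sum of these values over both modes is $\delta^2+d^2$ at both ends, so the same is true for the principal mode. By the choice of $b$, the two states are joined by a solution of the outer linear system.

For small $\delta$ this solution is really a flight. On bounded time intervals at its two ends it is $C^1$ close to straight rays that leave the disc $\{\sigma\leq1\}$ transversally. In the remaining part the principal mode has $|v|>1$, by concavity.

The left-hand sides of (\ref{flight}) contain exactly the transverse velocities. Therefore all the matching conditions together have the form
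\[
\zeta=\delta\,\mathcal F(\zeta,\delta),\qquad \zeta=(\zeta_j)\in c_0(\mathbb Z;\re^2).
\]
The map $\mathcal F$ and its derivative are bounded near $\zeta=0$, uniformly in $\delta$. It takes values in $c_0$ because $\mathcal F(0,\delta)$ has finite support. For large $J$ the right-hand side is thus a contraction of a small ball. Its fixed point, of norm $O(\delta)$, is an orbit from the simple mode $0$ to the simple mode $1$.

The linearized equation has no nonzero solution in $c_0$. A common tangent vector to the two invariant curves in a section would generate such a solution. Hence the connection is transverse in the two-mode system.

Now add the modes with $1-J\leq k\leq-1$. They vanish on the connection, and their linearized equations decouple. Along the connection all the numbers $a$ and $b$ lie in $[3/q,4]$. For these modes all the angles therefore lie in $[3q^{-J},4/q]$, and $|\sin\chi\sin\psi|\geq4q^{-2J}\geq8\delta$.

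Let $B$ be the supremum of $|v|$ at the crossing times, for a bounded solution of one of these linear equations. Inserting (\ref{flight}) in (\ref{passage}) gives $B\leq B/2$, so the solution is zero. The connection is therefore transverse in the whole system.

\head{Smoothing}

Fix $J$. As $N\to+\infty$, the functions (\ref{def:m}) converge to the step function boundedly, and in $C^1$ on compact sets that do not contain $1$.

Near a transverse crossing of the interface we can use $\sigma$ as the independent variable, because $\sigma'=2\sum_k\omega_kv_kp_k$ is nonzero and does not involve $m$. The system becomes $dz/d\sigma=X(z)+m(\sigma)Y(z)$, with $X$ and $Y$ smooth. By Gronwall's lemma, bounded convergence of $m$ in $L^1$ implies $C^1$ convergence of the transit maps and transit times across a thin layer.

Hence the two return maps, and the transit map along any fixed finite part of the connection, converge in $C^1$. Hyperbolic fixed points and transverse intersections persist under this convergence, see \cite{PdM}. We apply this first in the invariant two-mode subsystem, and then in the whole system. For large $N$ we obtain statement~(3), the hyperbolicity and the bound on the spectral radius in statement~(1), and $\tau\int_0^\tau\bar c<40/\delta$.

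It remains to recall Lyapunov's criterion, see \cite{MW}: if $\bar c$ is positive and $\tau$-periodic, and $0<\rho^2\tau\int_0^\tau\bar c\leq4$, then $|\tr\M(\rho)|<2$. For $\rho\leq2q^{-J-1}$ this product is at most $160/q<4$.
\end{proof}

\section{Quantitative estimates}\label{sec:quant}

From now on $m$, $h$, $q$, $J$, $\kappa$ are those of Proposition~\ref{prop:m}.

\begin{defn}[Schedule]
A \emph{schedule} is a finite or infinite sequence of positive integers $L_0,L_1,\dots$ such that $L_{n+1}\geq20L_n$, and at least one of the following conditions holds:
\[
\text{(S1)}\quad\sum_nL_nq^{-n}\leq2L_0,\qquad\qquad
\text{(S2)}\quad L_n\leq2q^{n-j}L_j\quad\text{whenever }j\leq n .
\]
\end{defn}

Every initial segment of a schedule is a schedule. In the next result it is essential that the constants do not depend on the length.

\begin{prop}[Cascades with a prescribed schedule]\label{prop:cascade}
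There exist $\eta\in(0,1)$ and positive constants $\gamma$, $L_*$, $C$ with the following property. Let $\omega_k\in[q^k,(1+\eta)q^k]$ be given for $k\geq-J$. To every schedule $(L_0,\dots,L_{n_*})$ with $L_0\geq L_*$ we can associate a solution to (\ref{sys}), with modes $-J\leq k\leq n_*+1$ and energy $h$, in such a way that the following statements hold.
\begin{enumerate}
\item \emph{(Position of the energy).} There are times $0=T_0<\dots<T_{n_*+1}$ such that
\[
\frac{L_n}{Cq^n}\leq T_{n+1}-T_n\leq\frac{CL_n}{q^n},\qquad
|z_n(t)|^2+|z_{n+1}(t)|^2\geq\frac1C\quad\forall t\in[T_n,T_{n+1}].
\]
\item \emph{(Initial data).} We have $|z_k(0)|\leq Ce^{-\gamma L_{k-1}}$ for $k\geq1$, and
\[
|z_0(0)-(0,\sqrt h)|+\sum_{k<0}|z_k(0)|\leq Ce^{-\gamma L_0}.
\]
\item \emph{(Dependence on the schedule).} If two schedules agree up to the index $n$, then the two solutions, with missing modes set to zero, satisfy
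\[
\sum_k|z_k(0)-\tilde z_k(0)|^2\leq Ce^{-\gamma L_n}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We choose, in this order, a small neighborhood $V$, a transit map $\mathcal T$, a small number $r$, the number $\eta:=r^2$, and a large $L_*$. Constants $C$ and symbols $O(\cdot)$ are uniform with respect to $r$, $L_*$, the schedule, and the number of modes.

\head{The model maps}

Let $\mathcal P$ be the return map to $\Sigma_0$, near the origin, for the system with $\omega_k=q^k$ and $-J\leq k\leq1$. In the plane of each mode we use coordinates along the stable and unstable eigenvectors of its block $\M(q^k)$. We write accordingly $x=(x^s,x^u)$, and $|x|$ is the maximum norm in these coordinates.

We say that a map $x\mapsto\hat x$ has \emph{cross form} $G$ if its graph is locally described by $(x^u,\hat x^s)=G(x^s,\hat x^u)$. The cross form of $D\mathcal P(0)$ has norm less than $1$. Fix $\kappa_0\in(0,\kappa]$ such that this norm is less than $\theta:=e^{-\kappa_0}$, and set $\gamma:=\kappa_0/2$. Let $V$ be a neighborhood of the origin in which the derivative of the cross form of $\mathcal P$ still has norm less than $\theta$. Three more smallness conditions on $V$ appear in (T1)--(T3) below.

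One tail of the heteroclinic connection meets $\Sigma_0$ in points $(\xi_j)_{j\leq0}$, and the other meets $\Sigma_1$ in points $(\xi_j')_{j\geq0}$. Both sequences tend to the origin. If we lower all indices of modes by one in the second sequence, both are orbits of $\mathcal P$. Let $\mathcal T$ be the transit map of the system in Proposition~\ref{prop:m}(3) from a neighborhood of $\xi_0$ to a neighborhood of $\xi_0'$.

Move $\xi_0$ and $\xi_0'$ farther and farther along the two tails. By transversality and the inclination lemma (see \cite{PdM}), $D\mathcal T$ maps the tangent space of the unstable manifold of the first simple mode onto a space that tends to the unstable space of the second one, with expansion tending to infinity. The analogous statement holds for $D\mathcal T^{-1}$ and the stable spaces. Hence the cross form of $D\mathcal T$ exists and tends to zero. We fix $\xi_0$ and $\xi_0'$ so that its norm is less than $\theta$, and all the points $\xi_j$, $\xi_j'$ lie in $V$.

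\head{Stages and nodes}

We look for a solution that goes through the \emph{stages} $n=0,\dots,n_*$. Stage $n$ consists of $L_n+1$ consecutive visits to $\Sigma_n$, called \emph{nodes}. The step between two nodes of the same stage is a \emph{turn}, and it is modeled on $\mathcal P$. The step from the last node of a stage to the first node of the next one is a \emph{transition}, and it is modeled on $\mathcal T$. We number all nodes consecutively from $0$, and we call $i_n$ the first node of stage $n$.

In stage $n$, and in the transition that follows it, we use $1/\omega_n$ as the unit of time and we set $\rho_k:=\omega_k/\omega_n$. The modes other than $z_n$ are called
\begin{itemize}
\item \emph{retired} if $k<n-J$,
\item \emph{active} if $n-J\leq k\leq n-1$ or $k=n+1$,
\item \emph{waiting} if $k\geq n+2$.
\end{itemize}
The state at node $i$ is $(x_i,y_i)$, where $x_i$ collects the active modes and $y_i$ the retired and waiting ones. The mode $z_n$ is determined by the energy.

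If $i=i_n+j$ with $0\leq j\leq L_n$, we define a reference point $\bar x_i$. For $j\leq L_n/2$ it is $\xi_j'$ (or $0$ if $n=0$), and for $j>L_n/2$ it is $\xi_{j-L_n}$. A state is \emph{admissible} if
\begin{equation}\label{adm}
|x_i-\bar x_i|\leq r,\qquad\sum_{\text{retired}}|z_k|^2\leq r^2,\qquad
|z_k|\leq w_k:=e^{-\kappa L_{k-1}/2}\ \text{ for waiting }k .
\end{equation}
For large $L_*$ we have $\sum_{\text{waiting}}\rho_k^2w_k^2\leq r^2$. Given two admissible states at the same node, we denote differences by $\Delta$, and we set
\[
D:=r\Big(\sum_{\text{retired}}|\Delta z_k|^2\Big)^{1/2}+\sum_{\text{waiting}}w_k|\Delta z_k| .
\]

\head{Estimates for one step}

Call \emph{passive} the modes that do not appear in the model map. These are the retired and waiting modes and, in a transition, also $z_{n-J}$, which then has size $O(r)$. The coefficient $c:=m(\sigma)$ satisfies $c'=2m'(\sigma)\sum_k\rho_kv_kp_k$, and
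\begin{equation}\label{hyp-en}
\left|(p_k^2+cv_k^2)'\right|\leq\frac{|c'|}{c}\,(p_k^2+cv_k^2).
\end{equation}

As long as $\sum_{\text{passive}}(1+\rho_k)^2|z_k|^2\leq1$, the derivative $c'$ is bounded. By (\ref{hyp-en}) this sum then remains $O(r^2)$ on bounded time intervals. Thus the other modes solve the model system, up to errors $O(r^2)$ in $\sigma$, in the frequencies, and in the energy. In particular the step is well defined, and its duration is close to that of the model. Each mode is multiplied by a matrix $\N_k=\N_k(x_i,y_i)$ with determinant $1$.

For two solutions, Duhamel's formula and (\ref{hyp-en}) give
\[
|\Delta z_k(t)|\leq C|\Delta z_k(0)|+C\rho_k|z_k(0)|\int_0^t|\Delta c|,\qquad
|\Delta c|\leq C\sum_k(|z_k|+|\tilde z_k|)|\Delta z_k| .
\]
The contribution of the passive modes to the last sum is therefore at most
\[
C\Big(r|\Delta x_i|+D+r^2\int_0^t|\Delta c|\Big).
\]
By Gronwall's lemma, the differences of the coefficients and of the durations are $O(|\Delta x_i|+D)$. Consequently
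\begin{equation}\label{est:N}
\|\N_k^{\pm1}\|\leq C,\qquad\|\Delta(\N_k^{\pm1})\|\leq C\rho_k(|\Delta x_i|+D).
\end{equation}

The same estimates, applied to the variational equations, show that the step differs from its model by $O(r^2)$ in value, and by $O(r)$ in the derivative with respect to $x_i$. A change of $y_i$ changes the resulting active modes by $O(D)$.

By the implicit function theorem the step has a cross form. In a transition we complete it with two prescriptions: \emph{the unstable coordinate of the mode $z_{n-J}$ at node $i$ is zero, and the stable coordinate of the mode $z_{n+2}$ at node $i+1$ is zero}. In both cases we obtain a relation
\begin{equation}\label{cross}
(x_i^u,x_{i+1}^s)=G_i(x_i^s,x_{i+1}^u,y_i),\qquad
|\Delta G_i|\leq\theta\max\{|\Delta x_i^s|,|\Delta x_{i+1}^u|\}+CD .
\end{equation}
The reference points satisfy this relation up to an error $O(r^2)$, plus an error in the middle of each stage that vanishes as $L_*\to+\infty$. For small $r$ and large $L_*$ we thus have
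\begin{equation}\label{box}
|G_i-(\bar x_i^u,\bar x_{i+1}^s)|\leq r\qquad\text{for admissible arguments.}
\end{equation}

We need more precise information on turns. For small $S,K\geq0$, consider the frozen oscillator
\begin{equation}\label{frozen}
v''+m(S+v^2)v=0,\qquad v(0)=0,\qquad v'(0)^2=h-K-M(S).
\end{equation}
Let $\tau_{S,K}$ be its period, let $c_{S,K}:=m(S+v^2)$, and let $\M(\rho,S,K)$ be the analogue of $\M(\rho)$. The quadratic form
\[
Q_{\rho,S,K}(z):=\rho^{-1}\det\left(\M(\rho,S,K)z,\,z\right)
\]
is invariant under $\M(\rho,S,K)$, and it is definite when the trace has modulus less than $2$. It extends smoothly to $\rho=0$, where it equals $\tau_{S,K}\,p^2+v^2\int_0^{\tau_{S,K}}c_{S,K}$. By Proposition~\ref{prop:m}(1) it is uniformly positive definite for $0\leq\rho\leq2q^{-J-1}$ and small $S$, $K$. This range contains the ratios $\rho_k$ of all retired modes.

If $V$ and $r$ are small, the coefficient of a turn is $C^1$ close to $\bar c$, and the following properties hold in every turn.
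\begin{description}
\item[\textmd{(T1)}] For an active mode, $\N_k$ preserves the cone where the unstable coordinate dominates, and expands it at least by $e^{\kappa_0}$ (by $e^\kappa$ if $k=n+1$). The same holds for $\N_k^{-1}$ and the opposite cone.
\item[\textmd{(T2)}] For every mode, $\|\N_k^{\pm1}\|\leq e^{5\kappa}$. This follows from (\ref{hyp-en}) and Proposition~\ref{prop:m}(2), since $c$ is close to $m(0)=1$ at the nodes.
\item[\textmd{(T3)}] For a retired mode, $\N_k$ has norm at most $e^{\gamma/4}$ with respect to $Q_{\rho_k,0,0}$.
\end{description}

\head{A fixed point}

Sequences of admissible states form a compact convex set in a finite dimensional space. Given such a sequence, we define a new one by three rules.
\begin{itemize}
\item The new active modes are given by the right-hand sides of (\ref{cross}). At the first node we set $x^s=0$, and at the last node $x^u=\bar x^u$.
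\item The new retired modes at node $i+1$ are obtained by applying the matrices $\N_k(x_i,y_i)$ to their old values at node $i$, and then projecting radially on the ball in (\ref{adm}).
\item Each new waiting mode at node $i$ is obtained by applying $\N_k(x_i,y_i)^{-1}$ to its old value at node $i+1$, and then projecting radially on the disc of radius $w_k$.
\end{itemize}
By (\ref{box}) this is a continuous map of the set into itself, and by Brouwer's theorem it has a fixed point. If no projection is effective, the fixed point is a true solution to (\ref{sys}). We now show that this is the case.

At the fixed point, each turn multiplies the active modes by their matrices $\N_k$. Every vector lies in one of the two cones of (T1). Hence, at node $i_n+j$, every active mode satisfies
\begin{equation}\label{est:active}
|z_k|\leq C\left(e^{-\kappa_0j}+e^{-\kappa_0(L_n-j)}\right).
\end{equation}
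The prescriptions of vanishing coordinates, together with (T1), give in addition
\begin{align}
|z_k|&\leq Ce^{-\kappa L_{k-1}}&&\text{at the first node of stage }k-1,\label{est:enter}\\
|z_k|&\leq Ce^{-\kappa_0L_{k+J}}&&\text{at the last node of stage }k+J<n_*,\label{est:exit}
\end{align}
and $|x_0|\leq Ce^{-\kappa_0L_0}$.

Consider a mode with $k\geq2$. Since $L_0+\dots+L_{k-2}\leq L_{k-1}/19$, estimates (T2) and (\ref{est:N}) show that any product of consecutive matrices $\N_k^{-1}$ before the node $i_{k-1}$ has norm at most
\begin{equation}\label{est:back}
C^k\exp\left(\tfrac5{19}\kappa L_{k-1}\right)\leq\exp\left(\tfrac3{10}\kappa L_{k-1}\right).
\end{equation}
By (\ref{est:enter}), the projection of a waiting mode is therefore never effective.

\head{Retired modes: individual estimates}

Assume by induction that the projection of the retired modes is not effective up to some node. Up to that node we have a true solution, and we continue it for one more step. It is enough to prove that $\sum_{\text{retired}}|z_k|^2<r^2$ at the end of this step. All the estimates below refer to this solution.

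At each node we define, with sums over the retired modes,
\[
S:=\sum v_k^2,\qquad K:=\sum p_k^2,\qquad g:=\sum\rho_k|z_k|^2,\qquad f:=\sum\rho_k^2|z_k|^2 .
\]
Let $E$ be the sum of $|z_k|^2$ over the active and waiting modes. By (\ref{adm}) and (\ref{est:active}), the sum of $E$ over the nodes of any stage is at most $C$.

During a turn, $S$ and $K$ change by $O(g)$. Hence the coefficient and the duration of the turn differ by $O(g+E)$ from those of (\ref{frozen}), and
\[
\N_k=\M(\rho_k,S,K)+O(\rho_k(g+E))
\]
for every retired mode. The quantity $Q_{\rho_k,S,K}(z_k)$ is thus multiplied by $1+O(g+\rho_kE)$.

In the transition after stage $n$, an already retired mode has $\N_k=I+O(\rho_k)$, and its ratio $\rho_k$ changes by $O(\rho_k)$. By (\ref{est:exit}), $S$ and $K$ change by $O(g+e^{-2\kappa_0L_n})$. The same quantity is therefore multiplied by $1+O(\rho_k+g+e^{-2\kappa_0L_n})$.

For fixed $k$, the ratios $\rho_k$ decrease geometrically from stage to stage. Let $\Gamma$ be the sum of $g$ over all previous nodes. Starting from (\ref{est:exit}), we conclude that there is a constant $C_1$ such that every retired mode satisfies
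\begin{equation}\label{est:ret}
|z_k|^2\leq C_1\exp\left(C_1\Gamma-2\kappa_0L_{k+J}\right).
\end{equation}

As long as $\Gamma\leq1$, in stage $n$ this gives
\begin{equation}\label{est:early}
S+K\leq Ce^{-\kappa_0L_0},\qquad g\leq Cq^{-n}e^{-\kappa_0L_0}.
\end{equation}
For large $L_*$, the inequality $\Gamma\leq1$ therefore persists through stage $n$ whenever $\sum_{j\leq n}L_jq^{-j}\leq4L_0^2$. This completes the induction under (S1). Under (S2) it covers all the stages $n\leq L_0$, and the first node of the next one.

\head{Retired modes: long times}

Assume now (S2) and $n>L_0$, and set $n':=\lceil n/4\rceil$. We claim that
\begin{equation}\label{boot}
C_1\Gamma\leq\kappa_0L_{n'}\qquad\text{at all nodes of stage }n .
\end{equation}

Suppose that (\ref{boot}) holds at some node. By (\ref{est:ret}), the modes with $k+J\geq n'$ contribute to $S+K$ at most $Ce^{-\kappa_0L_{n'}}$. This is less than $r^2q^{-2n}$, because $L_{n'}\geq20^{n/4}L_*$. The other retired modes have $\rho_k\leq2q^{-3n/4}$. By (\ref{adm}) we get
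\begin{equation}\label{est:gf}
g\leq Cr^2q^{-3n/4},\qquad f\leq Cr^2q^{-3n/2}.
\end{equation}
By (S2), stage $n$ then contributes to $\Gamma$ at most $Cr^2L_nq^{-3n/4}\leq Cr^2L_{n'}$. Each value of $n'$ occurs at most four times, and the schedule grows geometrically. Summing over the stages we get $\Gamma\leq1+Cr^2L_{n'}$. For small $r$ and large $L_*$, this proves (\ref{boot}) and (\ref{est:gf}) by induction on the node.

To bound $S+K$ we use the action $\mathcal I(S,K):=\oint p\,dv$ of the closed curve $p^2+M(S+v^2)=h-K$. The smooth function $W(S,K):=2\mathcal I(0,0)-2\mathcal I(S,K)$ satisfies
\[
\partial_SW=\int_0^{\tau_{S,K}}c_{S,K}(t)\,dt,\qquad\partial_KW=\tau_{S,K}.
\]
In particular $W$ is comparable to $S+K$.

During a turn we have $K'=-cS'$, $|S'|\leq Cg$, and $|S''|\leq Cf$. Up to errors $O(f+g(g+E))$, the increments of $S$ and $K$ are therefore
\[
S'(0)\,\tau_{S,K}\qquad\text{and}\qquad-S'(0)\int_0^{\tau_{S,K}}c_{S,K}(t)\,dt .
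\]
These two terms cancel in the increment of $W$. Since $g^2\leq(S+K)f\leq f$, a turn changes $W$ by $O(f+gE)$. A transition changes it by $O(g+e^{-2\kappa_0L_n})$.

Using (\ref{est:early}), (\ref{est:gf}) and $L_n\leq2L_0q^n$, we obtain
\[
S+K\leq CW\leq Ce^{-\kappa_0L_0}+C\sum_{n>L_0}\left(L_0q^{-n/2}+q^{-3n/4}+e^{-2\kappa_0L_n}\right).
\]
For large $L_*$ the right-hand side is less than $r^2$, and the induction is complete.

\head{Proof of statements (1) and (2)}

We now have a true solution. Let $T_n$ be the time of node $i_n$, and let $T_{n_*+1}$ be the time of the last node. In the original time variable, each step of stage $n$ has a duration comparable to $q^{-n}$. The solution is close to the simple mode $n$ in the turns, and to the rescaled connection in the transition. This proves statement~(1). Statement~(2) follows from (\ref{adm}), from $|x_0|\leq Ce^{-\kappa_0L_0}$, and from the value of the energy.

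\head{Proof of statement (3)}

We regard the two solutions as solutions of the same system. For $k\geq n+2$, let $w_k$ be the larger of the radii defined by the two schedules (or the only one that is defined). Let $I$ be the last node of stage $n$, so that $I\geq L_n$. Up to node $I$ the two solutions satisfy the same relations (\ref{cross}). Let $D_i$ be the value of $D$ at node $i$, and set
\[
X:=\max_{i\leq I}e^{-\gamma i}|\Delta x_i|,\qquad Y:=\max_{i\leq I}e^{-\gamma i}D_i .
\]
Since $\Delta x_0^s=0$ and $|\Delta x_I^u|\leq1$, from (\ref{cross}) we get $X\leq\theta e^\gamma X+CY+e^{-\gamma I}$. As $\theta e^\gamma<1$, this means that
\begin{equation}\label{est:X}
X\leq CY+Ce^{-\gamma L_n}.
\end{equation}

For a retired mode, the product of the matrices $\N_k$ from node $l$ to node $i$ has norm at most $Ce^{\gamma(i-l)/2}$. Indeed, (T3) applies within each stage, and the number of transitions is at most $1+(i-l)/L_*$. At the moment of its retirement, the difference of a mode is controlled by $|\Delta x_l|$. Variation of constants and (\ref{est:N}) give, at node $i$,
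\[
\Big(\sum_{\text{retired}}|\Delta z_k|^2\Big)^{1/2}\leq C\sum_{l<i}e^{\gamma(i-l)/2}(|\Delta x_l|+D_l)\leq Ce^{\gamma i}(X+Y).
\]

For a waiting mode with $k\leq n+1$ we apply variation of constants backwards from the node $i_{k-1}$, where the mode is active. We use (\ref{est:N}), (\ref{est:back}), and the inequalities $i_{k-1}\leq L_{k-1}/10$ and $i_{k-1}q^kw_k\leq C$. We find that
\[
w_k|\Delta z_k|\leq Cw_k\exp\left(\tfrac3{10}\kappa L_{k-1}+\gamma i_{k-1}\right)(X+Y)\leq Ce^{-\kappa L_{k-1}/10}(X+Y).
\]
For large $L_*$, the sum of these terms is at most $r(X+Y)$.

The waiting modes with $k\geq n+2$ contribute to $D_i$ at most $2\sum w_k^2\leq Ce^{-\kappa L_n}$. In conclusion
\[
Y\leq Cr(X+Y)+Ce^{-\kappa L_n}.
\]
For small $r$, this inequality and (\ref{est:X}) give $X+Y\leq Ce^{-\gamma L_n}$.

In particular $|\Delta x_0|+D_0\leq Ce^{-\gamma L_n}$. At node $0$ there are no retired modes. The waiting ones satisfy $|\Delta z_k|^2\leq2w_k|\Delta z_k|$, and the energy gives $|\Delta z_0|\leq C(|\Delta x_0|+D_0)$. Statement~(3) follows.
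\end{proof}

We now return to problem (\ref{K}), and we let the length of the schedule tend to infinity. By (Hp-$S$) we can fix $\Lambda\geq q^J$ and, for every $k\geq-J$, a unit vector $\hat e_k$ of the basis such that
\[
A\hat e_k=\mu_k^2\hat e_k,\qquad \Lambda q^k\leq\mu_k\leq(1+\eta)\Lambda q^k .
\]
If $(z_k)$ solves (\ref{sys}) with $\omega_k:=\mu_k/\Lambda$, then
\begin{equation}\label{embed}
u(t):=\sum_k\mu_k^{-1}v_k(\Lambda t)\,\hat e_k
\end{equation}
solves (\ref{K}). The coefficient $a_j(U(t))$ that corresponds to $\hat e_k$ is $|z_k(\Lambda t)|^2$; for a datum $U$ we denote it by $\hat a_k(U)$. We set $\overline U:=(0,\sqrt h\,\hat e_0)$. From now on constants may depend on $\Lambda$.

\begin{prop}[Infinite cascades]\label{prop:infinite}
To every infinite schedule $L$ with $L_0\geq L_*$ we can associate a smooth datum $U^L$ with energy $h$, with components only along the vectors $\hat e_k$, such that the following statements hold.
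\begin{enumerate}
\item We have $\hat a_k(U^L)\leq Ce^{-2\gamma L_{k-1}}$ for $k\geq1$, and $\|U^L-\overline U\|_\alpha\leq C_\alpha e^{-\gamma L_0/4}$.
\item If $L$ and $L'$ agree up to the index $n$, then $\|U^L-U^{L'}\|_\alpha\leq C_\alpha e^{-\gamma L_n/4}$.
\item Let $t_n:=\sum_{j<n}L_jq^{-j}$. If $t_\infty$ is finite, then $\LS(U^L)\leq Ct_\infty$. If $t_\infty$ is infinite, then
\[
\sum_{k\geq n}\hat a_k(U^L(t))\geq\frac1C\qquad\text{whenever}\quad Ct_n\leq t<\LS(U^L).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $U_{n_*}$ be the datum obtained from $(L_0,\dots,L_{n_*})$ through Proposition~\ref{prop:cascade} and (\ref{embed}). By statement~(2) of that proposition, these data are bounded in every norm $\|\cdot\|_\alpha$, uniformly in $L$. By statement~(3) they form a Cauchy sequence for $\|\cdot\|_0$. Since $\|\cdot\|_\alpha^2\leq\|\cdot\|_0\|\cdot\|_{2\alpha}$, they converge in all these norms to some $U^L$. The same inequality gives statements (1) and~(2).

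Let $t_\infty$ be finite. The solution with datum $U_{n_*}$ satisfies $\|U_{n_*}(t)\|_{1/4}^2\geq q^{n_*}/C$ at some time $t\leq Ct_\infty$. These lower bounds tend to infinity, which by Theorem~\ref{thm:B} is impossible if $\LS(U^L)>Ct_\infty$.

Let $t_\infty$ be infinite, and fix $t$ with $Ct_n\leq t<\LS(U^L)$. For large $n_*$, the time $\Lambda t$ lies in an interval $[T_j,T_{j+1}]$ with $j\geq n$. Thus the required inequality holds for $U_{n_*}(t)$, and by Theorem~\ref{thm:B} it passes to the limit.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:lower} and Corollary~\ref{cor:lower}}

Here $m$ and $A$ are arbitrary. Set $c(t):=m(|A^{1/2}u(t)|^2)$ and $G(t):=\int_0^t|c'|/c$. Conservation of energy and (\ref{hyp-en}) give
\[
\sum_ja_j(U(t))\leq C,\qquad a_j(U(t))\leq Ce^{G(t)}a_j(U),\qquad G'(t)\leq C\sum_j\lambda_ja_j(U(t)),
\]
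with $C$ depending only on $m$ and $h$. Splitting the last sum at any $\lambda\geq1$, we obtain
\[
G'(t)\leq C\left(\lambda+e^{G(t)}R_U(\lambda)\right).
\]

The function $\ell(\lambda):=\log^+(1/R_U(\lambda))$, with values in $[0,+\infty]$, is nondecreasing and tends to infinity. For $s\geq0$ let $\lambda(s):=\inf\{\lambda\geq1:\ell(\lambda)>s\}$. Letting $\lambda$ decrease to $\lambda(G(t))$, we get $G'(t)\leq2C\lambda(G(t))$. By Fubini's theorem it follows that
\begin{equation}\label{est:G}
\int_1^{+\infty}\min\{\ell(\lambda),G(t)\}\,\frac{d\lambda}{\lambda^2}=\int_0^{G(t)}\frac{ds}{\lambda(s)}\leq2Ct .
\end{equation}
If $\LS(U)$ is finite, then $G(t)\to+\infty$ as $t\to\LS(U)$, since otherwise $\|U(t)\|_{1/4}$ would be bounded.ith (\ref{est:G}), this proves (\ref{th:lower}).

Now let $\|V-U\|_\alpha\leq\ep<1$. The energy of $V$ is bounded in terms of $U$, and $R_V^{1/2}\leq R_U^{1/2}+\ep$. If $U$ has finitely many components, then $R_V(\lambda)\leq\ep^2$ for large $\lambda$, and statement~(1) of the corollary follows.

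If $U\in\G_\varphi$, then $R_U(\lambda)\leq Ce^{-\varphi(\lambda)}$. So the solution is global when $\varphi$ is quasi-analytic, and
\[
\log(1/R_V(\lambda))\geq\min\{\varphi(\lambda),|\log\ep|\}-C .
\]
This gives the bound on $\LS_\alpha(U,\ep)$.

Finally, (\ref{est:G}) implies that $\Psi(G(t))\leq C(1+t)$, while $\Psi(\varphi(\lambda)/2)\geq\Phi(\lambda)/2$. Hence $G(t)\leq\varphi(\lambda)/2$ for $t<c\,\Phi(\lambda)-C$. For these times $R_{U(t)}(\lambda)\leq Ce^{G(t)}R_U(\lambda)\leq Ce^{-\varphi(\lambda)/2}$.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

The lower bounds are contained in Corollary~\ref{cor:lower}, because $\Psi(s)\to+\infty$ for quasi-analytic weights. We prove the upper bounds and (\ref{th:growth}).

\head{Finite dimensional data}

Given a small $\ep$, take $L_0:=\lceil8|\log\ep|/\gamma\rceil$ and $L_n:=20^nL_0$. This schedule satisfies (S1). Proposition~\ref{prop:infinite} gives $\|U^L-\overline U\|_\alpha\leq C_\alpha\ep^2\leq\ep$ and $\LS(U^L)\leq C|\log\ep|$.

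\head{The schedule of a weight}

Let $\varphi$ be any weight, and let $B\geq\max\{L_*,20\}$. We set $\sigma_n:=2\Lambda q^{n+1}$ and $\varphi_n:=\varphi(\sigma_n)/\gamma$, and we define
\begin{equation}\label{def:L}
\tilde L_0:=\max\{B,\varphi_0\},\qquad \tilde L_{n+1}:=\max\{21\tilde L_n,\varphi_{n+1}\},\qquad L_n:=\lceil\tilde L_n\rceil .
\end{equation}
Then $L_{n+1}\geq20L_n$ and $\tilde L_n\leq21^n\tilde L_0+\sum_{j=1}^n21^{n-j}\varphi_j$. Therefore
\begin{equation}\label{est:sum}
\sum_{j=0}^nL_jq^{-j}\leq\frac43\Big(\tilde L_0+\sum_{j=1}^n\varphi_jq^{-j}\Big).
\end{equation}
To pass from sums to integrals we use that every nonnegative nondecreasing function $F$ satisfies
\begin{equation}\label{est:int}
F(\sigma_j)q^{-j}\leq C\int_{\sigma_j}^{\sigma_{j+1}}\frac{F(\sigma)}{\sigma^2}\,d\sigma .
\end{equation}

If $L$ is a schedule, then $U^L\in\G_\varphi$. Indeed $\varphi(\mu_k)\leq\gamma L_{k-1}$ for $k\geq1$, and hence
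\begin{equation}\label{est:class}
\sum_{k\geq1}(1+\mu_k)e^{\varphi(\mu_k)}\hat a_k(U^L)\leq C\sum_{k\geq1}q^ke^{-\gamma L_{k-1}}\leq C,
\end{equation}
with $C$ independent of $\varphi$.

\head{Analytic and quasi-analytic data}

Now let $\varphi$ be as in statement~(2), and fix $B$. In this paragraph and the next one constants may depend on $\varphi$. Since $\varphi(\sigma)/\sigma$ is nonincreasing, we have $\varphi_{n+1}\leq q\varphi_n$, and so $\tilde L_{n+1}\leq q\tilde L_n$. Thus $L$ satisfies (S2). We take $U:=U^L$.

Given a small $\ep$, let $n\geq1$ be the first index with $L_n\geq8|\log\ep|/\gamma$. Define
\[
L_j':=L_j\quad\text{for }j\leq n,\qquad L_j':=20^{j-n}L_n\quad\text{for }j>n .
\]
This schedule again satisfies (S2), and $\|U^{L'}-U\|_\alpha\leq C_\alpha\ep^2\leq\ep$. By Proposition~\ref{prop:infinite}(3), then (S2), and then (\ref{est:sum}), we have
\[
\LS(U^{L'})\leq C\sum_{j\leq n}L_jq^{-j}\leq C\sum_{j<n}L_jq^{-j}\leq C\Big(1+\sum_{1\leq j<n}\varphi_jq^{-j}\Big).
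\]
For $j<n$ we have $\varphi_j\leq L_j<8|\log\ep|/\gamma$, and therefore $\varphi_j\leq C\min\{\varphi(\sigma_j),|\log\ep|\}$. By (\ref{est:int}) we conclude that $\LS(U^{L'})\leq C(1+\Psi(|\log\ep|))$.

\head{Growth}

The solution with datum $U$ is global by Corollary~\ref{cor:lower}. Hence $t_\infty$ is infinite in Proposition~\ref{prop:infinite}(3). Given $\lambda\geq1$, let $n\geq0$ be the first index with $\Lambda q^n>\lambda$, so that $\sigma_n\leq C\lambda$. By (\ref{est:sum}) and (\ref{est:int}),
\[
t_n\leq C(1+\Phi(\sigma_n))\leq C(1+\Phi(\lambda)),
\]
where the last step uses that $\varphi(\sigma)/\sigma$ is bounded for $\sigma\geq1$. Now (\ref{th:growth}) follows from Proposition~\ref{prop:infinite}(3).
\qed

\subsection{Proof of Theorem~\ref{thm:integral}}

Let $\lambda_*:=\mu_0$. In (\ref{def:L}) we choose
\[
B:=\max\Big\{L_*,\,20,\,2\sum_{j\geq0}\varphi_jq^{-j}\Big\}.
\]
By (\ref{est:int}) we have $B\leq C\big(1+\int_{\lambda_*}^{+\infty}\varphi(\sigma)\sigma^{-2}\,d\sigma\big)$, with $C$ independent of $\varphi$. Moreover $\tilde L_0=B$, and (\ref{est:sum}) gives $\sum_jL_jq^{-j}\leq2B\leq2L_0$.

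Thus $L$ satisfies (S1), and Proposition~\ref{prop:infinite}(3) gives $\LS(U^L)\leq CB$. The estimate on the tail of $U^L$ follows from (\ref{est:class}).
\qed

\begin{thebibliography}{99}

\bibitem{AP} A.~Arosio, S.~Panizzi. On the well-posedness of the Kirchhoff string. \emph{Trans. Amer. Math. Soc.} 348 (1996), 305--330.

\bibitem{AA} S.~Aubry, G.~Abramovici. Chaotic trajectories in the standard map. The concept of anti-integrability. \emph{Phys. D} 43 (1990), 199--219.

\bibitem{BGGH} P.~Baldi, F.~Giuliani, M.~Guardia, E.~Haus. Effective chaos for the Kirchhoff equation on tori. arXiv:2303.00688.

\bibitem{BH1} P.~Baldi, E.~Haus. On the existence time for the Kirchhoff equation with periodic boundary conditions. \emph{Nonlinearity} 33 (2020), 196--223.

\bibitem{BH2} P.~Baldi, E.~Haus. Longer lifespan for many solutions of the Kirchhoff equation. \emph{SIAM J. Math. Anal.} 54 (2022), 306--342.

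\bibitem{BHMP} D.~Bambusi, E.~Haus, S.~Marrocco, M.~Procesi. On the integrability of the Kirchhoff--Pohozaev equation on tori and the classification of its solutions. arXiv:2609.01891.

\bibitem{Be} S.~Bernstein. Sur une classe d'\'equations fonctionnelles aux d\'eriv\'ees partielles. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 4 (1940), 17--26.

\bibitem{BM} S.~Bolotin, R.~S.~MacKay. Periodic and chaotic trajectories of the second species for the $n$-centre problem. \emph{Celestial Mech. Dynam. Astronom.} 77 (2000), 49--75.

\bibitem{CKV} L.~Campos, R.~Killip, M.~Visan. Existence and equicontinuity of solutions to the Kirchhoff--Pohozaev wave equation. arXiv:2608.25047.

\bibitem{GGqa} M.~Ghisi, M.~Gobbino. Kirchhoff equations from quasi-analytic to spectral-gap data. \emph{Bull. Lond. Math. Soc.} 43 (2011), 374--385.

\bibitem{GG} M.~Ghisi, M.~Gobbino. Almost global existence for Kirchhoff equations around global solutions. arXiv:2302.09873.

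\bibitem{GGroad} M.~Ghisi, M.~Gobbino. A road map to the blow-up for a Kirchhoff equation with external force. \emph{Nonlinearity} 37 (2024), 015012.

\bibitem{GGbill} M.~Ghisi, M.~Gobbino. Billiards, refraction, and blow-up for Kirchhoff equations. arXiv:2609.14502.

\bibitem{LX} J.~Liu, D.~Xiang. Almost global solutions of Kirchhoff equation. arXiv:2505.01248.

\bibitem{MW} W.~Magnus, S.~Winkler. \emph{Hill's equation}. Interscience, New York, 1966.

\bibitem{MN} T.~Matsuyama, L.~Neyt. A lower bound for the life span of solutions to the Kirchhoff equation with Gevrey data. arXiv:2201.02814.

\bibitem{Ni} K.~Nishihara. On a global solution of some quasilinear hyperbolic equation. \emph{Tokyo J. Math.} 7 (1984), 437--459.

\bibitem{PdM} J.~Palis, W.~de~Melo. \emph{Geometric theory of dynamical systems}. Springer, New York, 1982.

\bibitem{Po} S.~I.~Pokhozhaev. The Kirchhoff quasilinear hyperbolic equation. \emph{Differentsial'nye Uravneniya} 21 (1985), 101--108.

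\bibitem{Sh} L.~P.~Shilnikov. On a Poincar\'e--Birkhoff problem. \emph{Math. USSR-Sb.} 3 (1967), 353--371.

\end{thebibliography}

\end{document}
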